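\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Zd}{{\mathbb Z^d}}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\Cmax}{\mathcal C_{\max}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\indic}[1]{\mathbf 1\{#1\}}

\title{Critical percolation on tori in every dimension:\\
wrapping cycles and the largest cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
\textbf{Abstract:}
We study bond percolation on the torus of side $r$ at the critical point of $\Zd$, in an arbitrary dimension $d\ge2$.
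We prove that the probability that an occupied cycle wraps around the torus does not tend to zero.
It exceeds a positive constant, independent of $d$, on a set of side lengths whose lower logarithmic density is as close to $2/3$ as desired.
To our knowledge, no such bound was known for the nearest-neighbor model in any dimension $3\le d\le10$, even along a subsequence.
For every $r$, we show that the cube with periodic side walls is crossed with probability bounded away from zero.
We also show that, unless wrapping is nearly certain, the largest cluster has the size predicted by hyperscaling, which is the dimension-free form of the $V^{2/3}$ law.
The proofs rest on a two-sided comparison between the wrapping probability and the excess number of clusters on the torus.
A lower bound on the wrapping probability for \emph{all} $r$ is obtained under either of two standard hypotheses, but not unconditionally.
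\end{quote}

\section{Introduction}
\subsection{The model}
Bernoulli bond percolation with parameter $p$ is the random subgraph formed by declaring the edges of a graph \emph{occupied}, independently with probability $p$.
We write $\C(x)$ for the vertex set of the component, or \emph{cluster}, of $x$, and $A\conn B$ when some cluster meets both $A$ and $B$.
This paper compares critical percolation on $\Zd$ with percolation on the torus.
The dimension $d\ge2$ is arbitrary throughout.

\paragraph{Percolation on the lattice.}
We allow nearest-neighbor edges, in which case we put $L=1$, and spread-out edges, which join $x\ne y$ when $\|x-y\|_\infty\le L$.
The range $L$ need not be large.
The degree is $\Omega$, the law is $\Prob_{\Z,p}$, and $p_c\in(0,1)$ is the threshold for the existence of an infinite cluster.
We set $B_n=[-n,n]^d\cap\Zd$ and
\[
\theta_n(p)=\Prob_{\Z,p}\big(|\C(0)|\ge n\big),\qquad \theta_n=\theta_n(p_c).
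\]
Besides the Harris and BK inequalities \cite{Gri}, the proofs use one fact about percolation, the mean-field bound \cite{CC,DCT}: there is a $c>0$ such that
\begin{equation}\label{e:mf}
\Prob_{\Z,p}\big(|\C(0)|=\infty\big)\ge c\,(p-p_c)\qquad\text{for }p\ge p_c.
\end{equation}

\paragraph{Percolation on the torus.}
For $r\ge2L+1$, let $\T=\Zd/r\Zd$ with the edges inherited from $\Zd$.
It has $V=r^d$ vertices.
Percolation on $\T$ has law $\Prob_{\T,p}$, and $\Cmax$ denotes a largest cluster.
A \emph{cycle} is a closed path with no other repeated vertex.
When a cycle of $\T$ is lifted to $\Zd$, its two ends differ by $ru$ for some $u\in\Zd$, called the \emph{winding vector}.
The cycle \emph{wraps} if $u\ne0$.
The \emph{wrapping probability} is
\[
w_r(p)=\Prob_{\T,p}(\text{some occupied cycle wraps}),\qquad w_r=w_r(p_c).
\]

\paragraph{Outside high dimensions.}
Aizenman \cite{Aiz} predicted that the critical torus resembles the critical Erd\H{o}s--R\'enyi graph when $d>6$.
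Heydenreich and van der Hofstad \cite{HH1,HH2}, building on Borgs et al.\ \cite{BCHSS}, proved in high dimensions that $p_c$ lies inside the critical window of the torus and that $|\Cmax|$ has order $V^{2/3}$.
Van der Hofstad and Sapozhnikov \cite{HS} described the long cycles, and Blanc-Renaudie and Nachmias \cite{BRN} identified the scaling limit of the cluster sizes.
These works depend on the lace expansion, which for nearest-neighbor percolation is available when $d\ge11$ \cite{FH}.

One expects the torus to look critical at $p_c$ in every dimension.
The usual diagnostic is $w_r$: numerical work locates $p_c$ as the point where the wrapping probability has a non-trivial limit \cite{NZ}, and for $d=3$ the limit is estimated to be about $0.46$ \cite{WZZGD}.
For fixed $p\neq p_c$, it is known that $w_r(p)$ tends to $0$ below $p_c$ and to $1$ above it \cite{DKS}.
At $p_c$, a positive lower bound follows from Russo--Seymour--Welsh theory in the plane.
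In the intermediate dimensions it has not been excluded that $w_r\to0$, that is, that the torus still looks subcritical at $p_c$.
We exclude this.

\subsection{Wrapping and cluster sizes in every dimension}
Our main result needs no hypothesis on the dimension, on the range, or on the critical exponents.

\begin{theorem}[Critical tori wrap]\label{thm1}
For every $d\ge2$, in both models,
\begin{equation}\label{e:limsup}
\limsup_{r\to\infty}w_r\ge\frac1{4000}.
\end{equation}
Moreover, for every $\eta>0$ there is a $c_\eta>0$, depending on neither $d$ nor $L$, such that
\begin{equation}\label{e:density}
\liminf_{R\to\infty}\frac1{\log R}\sum_{r\le R}\frac{\indic{w_r\ge c_\eta}}{r}\ \ge\ \frac23-\eta .
\end{equation}
\end{theorem}

In particular, if the critical wrapping probability has a limit, then the limit is positive.

The next theorem concerns individual side lengths.
Cutting the torus open in the first direction gives the graph $\{0,\dots,r-1\}\times(\Z/r\Z)^{d-1}$, a cube with periodic side walls.
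We call it \emph{crossed} if an occupied path in it joins $\{x_1<L\}$ to $\{x_1\ge r-L\}$.

\begin{theorem}[Bounds for every side length]\label{thm2}
Let $d\ge2$.
\begin{itemize}
\item[(a)] There is a $c=c(d)>0$ such that, for every $r$, the cube with periodic side walls is crossed at $p_c$ with probability at least $c$.
\item[(b)] For every integer $K\ge2$ and $\eps\in(0,1)$ there is a $c=c(d,K,\eps)>0$ such that $w_r\ge c$ for every $r$ satisfying
\begin{equation}\label{e:H}
\Prob_{\Z,p_c}\big(B_r\conn\Zd\setminus B_{Kr}\big)\le1-\eps .
\end{equation}
\item[(c)] If $\inf_n\theta_{2n}/\theta_n>0$, then $\inf_r w_r>0$.
\end{itemize}
\end{theorem}

Condition \eqref{e:H} is a form of the crossing postulate of Borgs, Chayes, Kesten and Spencer \cite{BCKS1}, and is expected to hold for $d<6$.
The condition in (c) is expected in every dimension.
It is known in high dimensions, where $\theta_n$ has order $n^{-1/2}$ (see \cite{HHbook}).

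We turn to the largest cluster.
The lattice suggests the scale
\[
n_V=\max\{n\ge1:\ V\theta_n\ge n\},
\]
the largest $n$ for which clusters of size at least $n$ are expected to cover $n$ of $V$ given vertices.
If $\theta_n$ has order $n^{-1/\delta}$, then $n_V$ has order $V^{\delta/(\delta+1)}$.
The mean-field value $\delta=2$ gives $V^{2/3}$.

\begin{theorem}[The largest cluster]\label{thm3}
For all $d\ge2$, all $r$ and all $\omega\ge1$,
\begin{equation}\label{e:cmax}
\Prob_{\T,p_c}\Big(\omega^{-1}n_V\le|\Cmax|\le\omega\, n_V\Big)\ \ge\ 1-\frac{414}{(1-w_r)^2\,\omega}.
\end{equation}
Furthermore, $n_V\ge c\,V^{2/3}(\log V)^{-1/3}$ for some $c=c(d,L)>0$.
\end{theorem}

\begin{cor}[All directions, and the hyperscaling regime]\label{cor4}
Let $d\ge2$.
\begin{itemize}
\item[(a)] With $\Prob_{\T,p_c}$-probability at least $(c\,w_r)^d$, where $c=c(d)>0$, the winding vectors of the occupied cycles span $\R^d$.
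\item[(b)] Suppose that \eqref{e:H} holds for some $K,\eps$ and all large $r$.
Then $w_r$ is bounded away from both $0$ and $1$, and $|\Cmax|/n_V$ is tight in $(0,\infty)$.
\end{itemize}
\end{cor}

\subsection{Discussion and open problems}

\paragraph{Closing loops without planarity.}
A classical renormalization argument \cite{Kes} shows that a flat box is crossed in its easy direction with probability bounded below at $p_c$.
This produces long paths, but gives no control of where they end.
In the plane, such paths are joined into loops by forcing them to intersect, a step that has no counterpart for $d\ge3$.
Prescribing the endpoints and using the Harris inequality costs a power of $r$.
The standard coupling \cite{BS,HH1} does not help either, since it says that torus clusters are \emph{smaller} than lattice clusters.
The recently announced absence of an infinite cluster at $p_c$ in three dimensions \cite{OAI} is an upper bound on connectivity, and we do not use it.

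\paragraph{Periodic boundary conditions and hyperscaling.}
For boxes in $\Zd$, the size of the largest critical cluster was derived from a list of scaling postulates in \cite{BCKS2}.
On the torus, Theorem \ref{thm3} needs only that wrapping is not nearly certain.
It does not contain the $V^{2/3}$ theorem of \cite{HH2}, because $w_r$ is expected to tend to $1$ when $d>6$.
Rather, it shows that the same scale $n_V$ governs the complementary regime.

\paragraph{The method.}
We never construct a wrapping cycle.
Instead, we count clusters.
The torus has slightly more clusters per vertex than the lattice.
The total surplus is the \emph{excess cluster number}, introduced and measured by Ziff, Finch and Adamchik \cite{ZFA} and by Lorenz and Ziff \cite{LZ}.
Our key observation, Theorem \ref{thm:key}, is that the surplus is paid for by wrapping cycles, up to an absolute constant.
On the other hand, cluster sizes on a finite graph have exponential tails beyond the typical maximum, while on the critical lattice they do not.
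The lattice clusters that do not fit must break into pieces, and this creates a surplus.

Several ingredients are borrowed, and we include their short proofs.
Lemma \ref{lem:McD} is McDiarmid's comparison theorem \cite{McD}, and Lemma \ref{lem:EP} is a weak form of a theorem of Erd\H{o}s and P\'osa \cite{EP}.
Formula \eqref{e:kappa} for the cluster density is classical \cite{AKN}.
The combination of tree splitting with the BK inequality comes from Hutchcroft \cite{Hut}, and Lemma \ref{lem:tail} uses a change of measure in the spirit of Newman \cite{New}.

\paragraph{What remains open.}
We do not prove that $\inf_rw_r>0$ unconditionally.
By Theorem \ref{thm2}, a failure would require both that \eqref{e:H} fails and that $\theta_{2n}/\theta_n$ comes arbitrarily close to zero.
We also do not prove that $w_r$ stays away from $1$ when $d=3,4,5$, which by Theorem \ref{thm3} would establish hyperscaling for the largest cluster.
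Finally, Theorem \ref{thm2}(a) does not cover the cube with free side walls.

\section{Proof of Theorem \ref{thm1}}
Let $\kappa(p)=\E_{\Z,p}[1/|\C(0)|]$, with $1/\infty=0$, and let $\mathcal K$ be the number of clusters on the torus.
The excess cluster number is
\begin{equation}\label{e:bdef}
b_r(p)=\E_{\T,p}[\mathcal K]-V\kappa(p)
=V\Big(\E_{\T,p}\big[1/|\C(0)|\big]-\kappa(p)\Big).
\end{equation}
All our results come from the following comparison, which holds for every value of $p$.

\begin{theorem}[Excess clusters and wrapping]\label{thm:key}
For all $r$ and all $p<1$, writing $w=w_r(p)$,
\begin{equation}\label{e:key}
w\ \le\ b_r(p)\ \le\ \frac{25\,w(1+w)}{(1-w)^2}.
\end{equation}
In particular,
\begin{equation}\label{e:keycor}
w_r(p)\ge\min\{1/2,\ b_r(p)/150\}.
\end{equation}
\end{theorem}

It is complemented by a lower bound on the excess in terms of the lattice.

\begin{prop}[Large lattice clusters create an excess]\label{prop:excess}
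For all $r$, all $n\ge1$ and all $p>0$,
\begin{equation}\label{e:ex1}
b_r(p)\ge\frac V{2n}\Big(\theta_{2n}(p)-\Prob_{\T,p}\big(|\C(0)|\ge n\big)\Big).
\end{equation}
Moreover, with $x=V\theta_n(p)/n$,
\begin{equation}\label{e:ex2}
b_r(p)\ge\frac x6\Big(\frac{\theta_{6n}(p)}{\theta_n(p)}-x\Big).
\end{equation}
\end{prop}

We prepare the proofs with three combinatorial lemmas.

\begin{lemma}[Independent copies help, \cite{McD}]\label{lem:McD}
Let $\varphi:E'\to E$ be a map between countable sets, and let $\mathcal F$ be a family of finite subsets of $E'$, on each of which $\varphi$ is injective.
Occupy the elements of $E$ and of $E'$ independently with probability $p$.
Then
\[
\Prob\big(\varphi(A)\text{ is occupied for some }A\in\mathcal F\big)
\le\Prob\big(A\text{ is occupied for some }A\in\mathcal F\big).
\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $\mathcal F$, $E$ and $E'$ are finite.
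Let $\mathcal A$ be the event that some $A\in\mathcal F$ is occupied.
If each $e'\in E'$ is given the state of $\varphi(e')$, then $\mathcal A$ has the probability on the left.
Now treat the fibers $\varphi^{-1}(e)$ one at a time, replacing the common state of the fiber by independent states.
Condition on all states outside the current fiber.
Each $A$ meets the fiber at most once.
Hence either $\mathcal A$ is already decided, or there is a non-empty subset $I$ of the fiber such that $\mathcal A$ occurs exactly when some element of $I$ is occupied.
In the latter case the replacement changes the conditional probability from $p$ to $1-(1-p)^{|I|}\ge p$.
\end{proof}

We apply the lemma to covering maps $\varphi:G'\to G$ between $\Zd$ and its quotients.
Let $\varphi(x')=x$, let $S$ be a set of vertices of $G$, and let $S'=\varphi^{-1}(S)$.
A tree in $G$ containing $x$ lifts to a tree containing $x'$, on which $\varphi$ is injective.
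Therefore
\begin{align}
\Prob_{G,p}\big(|\C(x)\cap S|\ge n\big)&\le\Prob_{G',p}\big(|\C(x')\cap S'|\ge n\big),\label{e:dom1}\\
\Prob_{G,p}\big(|\C(x)|\ge n\text{ or }x\conn S\big)&\le\Prob_{G',p}\big(|\C(x')|\ge n\text{ or }x'\conn S'\big).\label{e:dom2}
\end{align}
In particular, we recover the known bound $\Prob_{\T,p}(|\C(0)|\ge n)\le\theta_n(p)$.

The \emph{cycle rank} of a finite graph is the number of edges, minus the number of vertices, plus the number of components.

\begin{lemma}[Disjoint cycles, \cite{EP}]\label{lem:EP}
A finite graph of cycle rank $m$ contains at least $\sqrt m/5$ edge-disjoint cycles.
\end{lemma}

\begin{proof}
Let $m\ge1$.
Repeatedly delete vertices of degree at most one.
Then repeatedly suppress vertices of degree two that carry no loop, merging their two edges.
The resulting multigraph has cycle rank $m$.
We claim that it has a cycle with at most $2\log_2m+4$ edges.

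This is clear if it has a loop.
Otherwise all its degrees are at least three, so its number $n$ of vertices satisfies $m\ge 3n/2-n$, that is, $n\le2m$.
If it has no cycle of length at most $2j$, then the non-backtracking walks of length $j$ from a fixed vertex have distinct endpoints, so $2^j\le n$.
Taking $j=\lfloor\log_2n\rfloor+1$ proves the claim.

Delete the edges of the corresponding cycle from the original graph.
Each edge of the multigraph represents a path whose deletion lowers the cycle rank by at most one.
So the rank drops by at most $2\log_2m+4\le5\sqrt m$.
Repeating this until the rank is zero produces at least $\sqrt m/5$ edge-disjoint cycles.
\end{proof}

\begin{lemma}[Splitting a tree]\label{lem:tree}
Let $s\ge1$.
A finite tree with at least $s$ edges is the union of two edge-disjoint subtrees, the first having at least $s$ and fewer than $2s$ edges.
The second may be a single vertex.
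\end{lemma}

\begin{proof}
Root the tree.
Among the vertices with at least $s$ edges below them, let $v$ be one farthest from the root.
Each branch below $v$, including its edge at $v$, has at most $s$ edges.
Collect such branches until their total first reaches $s$.
They form the first subtree, and the remaining edges together with $v$ form the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
\emph{Step 1: the cluster density on the lattice.}
Let $k_n$ be the number of clusters of the configuration restricted to $B_n$.
Thus $k_n=\sum_{x\in B_n}1/|\C_n(x)|$, where $\C_n(x)$ is the cluster of $x$ within $B_n$.
For fixed $m$, all but $o(|B_n|)$ vertices $x$ satisfy $x+B_m\subset B_n$.
By monotonicity it follows that, under any translation-invariant law,
\begin{equation}\label{e:box}
\lim_{n\to\infty}\E[k_n]/|B_n|=\E\big[1/|\C(0)|\big].
\end{equation}
Let $J_e$ be the event that the endpoints of $e$ are joined by an occupied path that avoids $e$.
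Give the edges independent uniform labels $U_e\in[0,1]$, and insert those with $U_e\le p$ in increasing order.
An insertion lowers $k_n$ by one, unless the endpoints are already joined within $B_n$.
Conditioning on $U_e=t$, dividing by $|B_n|$ and passing to the limit in the same way gives
\begin{equation}\label{e:kappa}
1-\kappa(p)=\frac12\sum_{e\ni0}\int_0^p\big(1-\Prob_{\Z,t}(J_e)\big)\,dt .
\end{equation}

\emph{Step 2: a subgraph of the torus in which every cycle wraps.}
Give the edges of $\T$ independent uniform labels, and call $e$ occupied if $U_e\le p$.
Let $F$ be the spanning subgraph of $\T$ consisting of those occupied edges that do not carry the largest label of any non-wrapping cycle.
It has two properties.
\begin{itemize}
\item[(i)] Every cycle of $F$ wraps, since otherwise its edge with the largest label would not belong to $F$.
\item[(ii)] $F$ has the same components as the occupied graph.
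Indeed, the endpoints of an occupied edge outside $F$ are joined by edges with smaller labels, and hence by edges of $F$, by induction on the labels.
\end{itemize}

Fix an edge $e$ of $\T$ and a lift $\tilde e$ to $\Zd$.
Let $J'_e$ be the event that some non-wrapping cycle through $e$ has all its other edges occupied.
Each non-wrapping cycle through $e$ lifts to a cycle through $\tilde e$ on which the projection is injective.
Lemma \ref{lem:McD} therefore gives $\Prob_{\T,t}(J'_e)\le\Prob_{\Z,t}(J_{\tilde e})$ for every $t$.
Writing $|F|$ for the number of edges of $F$, we obtain from \eqref{e:kappa} that
\[
\E|F|=\sum_{e}\int_0^p\big(1-\Prob_{\T,t}(J'_e)\big)\,dt
\ \ge\ \sum_{e}\int_0^p\big(1-\Prob_{\Z,t}(J_{\tilde e})\big)\,dt=V\big(1-\kappa(p)\big).
\]
By (ii), the cycle rank of $F$ is $\mathcal N=|F|-V+\mathcal K$.
Consequently
\begin{equation}\label{e:rank}
b_r(p)=\E[\mathcal K]-V\kappa(p)\le\E[\mathcal N].
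\end{equation}

\emph{Step 3: the upper bound.}
Let $D$ be the maximal number of edge-disjoint occupied wrapping cycles.
By (i) and Lemma \ref{lem:EP}, $\mathcal N\le25D^2$.
By the BK inequality, $\Prob_{\T,p}(D\ge k)\le w^k$.
Hence
\[
b_r(p)\le25\,\E[D^2]\le25\sum_{k\ge1}(2k-1)w^k=\frac{25\,w(1+w)}{(1-w)^2}.
\]
For $w\le1/2$ the right side is at most $150w$, which gives \eqref{e:keycor}.

\emph{Step 4: the lower bound.}
Fix an edge $e$ of $\T$ and the states of all lattice edges that are not lifts of $e$.
Let $f(t)$ be the expectation of $k_n$ when the lifts of $e$ are occupied independently with probability $t$.
Then $-f'(t)$ is the expected number of lifts in $B_n$ whose endpoints are not otherwise joined within $B_n$.
This decreases in $t$, so $f$ is convex and $f(p)\le pf(1)+(1-p)f(0)$.
Thus, giving all lifts of $e$ a common state can only increase $\E[k_n]$.

Do this for every $e$ in turn.
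The result is the periodic lift of percolation on $\T$.
In this lift, the cluster of the origin is infinite if its torus cluster contains a wrapping cycle, and has the same size as its torus cluster otherwise.
By \eqref{e:box}, $V\kappa(p)$ is at most the expected number of torus clusters without a wrapping cycle.
So $b_r(p)$ is at least the expected number of clusters with one, which is at least $w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:excess}]
Write $t_k=\Prob_{\T,p}(|\C(0)|\ge k)$.
Since $1/n=1-\sum_{k=2}^n\frac1{k(k-1)}$ for $1\le n\le\infty$, definition \eqref{e:bdef} becomes
\[
b_r(p)=V\sum_{k\ge2}\frac{\theta_k(p)-t_k}{k(k-1)}.
\]
Every term is non-negative by \eqref{e:dom1}.
Keeping the terms with $n<k\le2n$ and using monotonicity in $k$ proves \eqref{e:ex1}.

Let $n\ge2$, and suppose that $|\C(0)|\ge3n$ on the torus.
Apply Lemma \ref{lem:tree} with $s=n-1$ to a spanning tree of $\C(0)$.
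Both subtrees have at least $n$ vertices, and one of them contains $0$.
By the BK and Markov inequalities,
\[
t_{3n}\le t_n\,\Prob_{\T,p}\big(|\Cmax|\ge n\big)\le t_n\cdot\frac{Vt_n}{n}\le x\,\theta_n(p).
\]
The bound $t_{3n}\le x\,\theta_n(p)$ is trivial for $n=1$.
Inserting it into \eqref{e:ex1}, with $3n$ in place of $n$, gives \eqref{e:ex2}.
\end{proof}

To make \eqref{e:ex2} useful, we need scales at which $\theta_{6n}/\theta_n$ is not small.
They are supplied by a pointwise form of the exponent inequality $\delta\ge2$.

\begin{lemma}[The critical volume tail]\label{lem:tail}
There is a $c=c(d,L)>0$ such that $\theta_n\ge c\,(n\log n)^{-1/2}$ for all $n\ge2$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large.
Reveal one at a time the edges incident to the part of $\C(0)$ found so far, until $n$ vertices are found or no such edge is left.
At most $\Omega n$ edges are revealed.
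Hence $\{|\C(0)|\ge n\}$ is determined by $\Omega n$ independent Bernoulli variables, through a rule that does not depend on $p$.

Let $Q$ be the likelihood ratio of these variables at $p_c+\eps$ with respect to $p_c$.
It is a product of independent factors $1+\eps\xi\le e^{\eps\xi}$, where $\xi$ takes the values $1/p_c$ and $-1/(1-p_c)$ and has mean zero.
Hoeffding's lemma gives $\E[Q^s]\le e^{Cs^2\eps^2n}$ for $s>1$.
By \eqref{e:mf} and H\"older's inequality,
\[
c\,\eps\le\theta_n(p_c+\eps)\le\theta_n^{1-1/s}\,e^{Cs\eps^2n}.
\]
Choose $s=\log n$ and $\eps=(n\log n)^{-1/2}$.
The exponential is then a constant, and $\eps^{1/(s-1)}\ge e^{-2}$, so $\theta_n\ge c'\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $\rho_j=\theta_{6^{j+1}}/\theta_{6^j}\in(0,1]$ and $v_j=6^j/\theta_{6^j}$, so that $v_{j+1}\ge6v_j$.
With $n=6^j$, inequality \eqref{e:ex2} reads
\begin{equation}\label{e:bj}
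b_r(p_c)\ge\frac x6(\rho_j-x),\qquad x=V/v_j .
\end{equation}
Lemma \ref{lem:tail} gives, as $J\to\infty$,
\begin{equation}\label{e:budget}
\sum_{j<J}\log\frac1{\rho_j}=\log\frac1{\theta_{6^J}}\le\Big(\frac12+o(1)\Big)J\log6 .
\end{equation}

By \eqref{e:budget}, $\rho_j\ge6^{-1/2}-o(1)$ along a subsequence.
Along it, choose integers $r_j\to\infty$ such that $r_j^d/(\rho_jv_j)\to1/2$.
Then \eqref{e:bj} gives
\[
b_{r_j}(p_c)\ge\rho_j^2/24-o(1)\ge1/144-o(1).
\]
For $w\le1/4000$, the right side of \eqref{e:key} is less than $1/159$.
This proves \eqref{e:limsup}.

For \eqref{e:density}, fix $\eps\in(0,1/6)$ and call $j$ \emph{good} if $\rho_j\ge\eps$.
The intervals $I_j=(\eps v_j/12,\ \eps v_j/2]$ are disjoint.
If $j$ is good and $r^d\in I_j$, then $b_r(p_c)\ge\eps^2/144$ by \eqref{e:bj}, and therefore $w_r\ge\eps^2/21600$ by \eqref{e:keycor}.
Also,
\[
\sum_{r:\ r^d\in I_j}\frac1r\ \longrightarrow\ \frac{\log6}d\qquad\text{as }j\to\infty .
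\]
Given $R$, let $J$ be the least index with $v_J>R^d$.
Then $I_j\subset(0,R^d]$ for all $j<J$.
By \eqref{e:budget},
\[
d\log R<\log v_J\le\big(\tfrac32+o(1)\big)J\log6,
\]
and at most $(\gamma+o(1))J$ of the indices $j<J$ fail to be good, where $\gamma=\log6/(2\log(1/\eps))$.
It follows that
\[
\sum_{r\le R}\frac{\indic{w_r\ge\eps^2/21600}}r
\ \ge\ \big(1-\gamma-o(1)\big)\frac{J\log6}d
\ \ge\ \Big(\frac23(1-\gamma)-o(1)\Big)\log R .
\]
Choosing $\eps$ so that $\gamma\le\eta$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm2}}
Parts (a) and (b) are proved by measuring clusters by their length instead of their volume.
On the cylinder $\Z\times(\Z/r\Z)^{d-1}$, let $\sigma_r(K)$ be the probability at $p_c$ that $\{0\le x_1<r\}\conn\{x_1>Kr\}$.

\begin{prop}[Either long cylinders are crossed or the torus wraps]\label{prop:cyl}
For every integer $K\ge2$ and $\eps\in(0,1)$ there is a $c=c(d,K,\eps)>0$ such that $\sigma_r(K)\le1-\eps$ implies $w_r\ge c$.
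\end{prop}

We work on the elongated torus
\[
\T'=(\Z/2\ell\Z)\times(\Z/r\Z)^{d-1},\qquad \ell=mr,
\]
where the integer $m\ge1$ will be chosen later.
It covers $\T$ with degree $2m$.
Define its excess $b'(p)$ as in \eqref{e:bdef}.
By \eqref{e:dom1}, $\E_{\T',p}[1/|\C(0)|]\le\E_{\T,p}[1/|\C(0)|]$, and hence
\begin{equation}\label{e:cover}
b'(p)\le2m\,b_r(p).
\end{equation}
For each $x\in\T'$ fix a lift $\tilde x\in\Zd$.
For $S\subset\T'$, write $\tilde S$ for its full preimage in $\Zd$, and put
\[
N_{\T'}(S)=\sum_{x\in\T'}\E_{\T',p}\Big[\frac{\indic{x\conn S}}{|\C(x)|}\Big],\qquad
N_{\Z}(S)=\sum_{x\in\T'}\E_{\Z,p}\Big[\frac{\indic{\tilde x\conn\tilde S}}{|\C(\tilde x)|}\Big].
\]
The first quantity is the expected number of clusters that meet $S$.
The second is the corresponding number per period on the lattice.

\begin{lemma}[Counting the clusters that meet a set]\label{lem:sets}
If all lattice clusters are almost surely finite at $p$, then for every $S\subset\T'$,
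\[
0\le N_{\T'}(S)-N_\Z(S)\le b'(p).
\]
\end{lemma}

\begin{proof}
On the lattice, let each $x\in\tilde S$ send mass $1/(|\C(x)|\,|\C(x)\cap\tilde S|)$ to each vertex of its cluster.
The expected transport is invariant under the period lattice of $\T'$, so the mass sent per period equals the mass received per period.
This gives
\[
N_\Z(S)=\sum_{x\in S}\E_{\Z,p}\big[1/|\C(\tilde x)\cap\tilde S|\big].
\]
The analogous identity holds on $\T'$, so the lower bound follows from \eqref{e:dom1}.

On either graph,
\[
\E\Big[\frac{\indic{x\not\conn S}}{|\C(x)|}\Big]=\sum_{n\ge1}\frac{\Prob\big(|\C(x)|\le n,\ x\not\conn S\big)}{n(n+1)},
\]
with $x,S$ replaced by $\tilde x,\tilde S$ on the lattice.
By \eqref{e:dom2}, this is at least as large on $\T'$ as on $\Zd$.
Summing over $x$ shows that the clusters avoiding $S$ also make a non-negative contribution to the excess.
The two contributions add up to $b'(p)$, which proves the upper bound.
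\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cyl}]
\emph{Step 1: the choice of $p$.}
Let $g=4^{-d}/2$.
By continuity there is a $p$ with $\Prob_{\Z,p}(B_\ell\conn\Zd\setminus B_{3\ell})=g$.
Since $L\le\ell$, the first vertex of a path outside $B_{3\ell}$ lies in $B_{4\ell}$.
This box is covered by $4^d$ translates of $B_\ell$ with centers in $B_{3\ell}$.
Restarting the path from that vertex, iterating, and using the BK inequality gives
\[
\Prob_{\Z,p}\big(B_\ell\conn\Zd\setminus B_{3k\ell}\big)\le g\,(4^dg)^{k-1}=g\,2^{1-k},\qquad k\ge1 .
\]
In particular, all clusters are almost surely finite at $p$, and $p\le p_c$.
The case $k=2$ shows that, with probability at least $g/2$, the box $B_\ell$ is connected to the complement of $B_{3\ell}$ but not to that of $B_{6\ell}$.
By symmetry,
\begin{equation}\label{e:long}
\Prob_{\Z,p}\big(\text{some cluster contained in }B_{6\ell}\text{ meets }B_\ell\text{ and }\{x_1>3\ell\}\big)\ge\frac g{4d}.
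\end{equation}

\emph{Step 2: long clusters on the lattice.}
In $\T'$, let $H=\{0\le x_1<L\}$ and $H'=\{\ell\le x_1<\ell+L\}$.
Put
\[
X_\Z=N_\Z(H)+N_\Z(H')-N_\Z(H\cup H'),
\]
and define $X_{\T'}$ in the same way.
These quantities count the clusters that meet both sets.
Lemma \ref{lem:sets} and \eqref{e:cover} give
\begin{equation}\label{e:XX}
X_\Z\le X_{\T'}+2m\,b_r(p).
\end{equation}
A cluster as in \eqref{e:long} meets both $\tilde H$ and $\tilde H'$.
A vertex of $\T'$ has at most $7(13m)^{d-1}$ lifts in $B_{6\ell}$.
Hence
\[
\frac g{4d}\le\sum_{x\in B_{6\ell}}\E_{\Z,p}\Big[\frac{\indic{x\conn\tilde H,\ x\conn\tilde H'}}{|\C(x)|}\Big]\le7(13m)^{d-1}X_\Z .
\]
Thus $X_\Z\ge c_1m^{1-d}$ for some $c_1=c_1(d)>0$.

\emph{Step 3: long clusters on $\T'$.}
For $a\in\Z$, let $E_a$ be the event that some occupied self-avoiding path of $\T'$ has a lift to the cylinder that starts in $\{a\le x_1<a+r\}$ and ends in $\{x_1>a+Kr\}$.
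By Lemma \ref{lem:McD} and $p\le p_c$,
\[
\Prob_{\T',p}(E_a)\le\sigma_r(K)\le1-\eps .
\]
Let $k=\lfloor m/(K+1)\rfloor$ and $a_i=i(K+1)r$.
Consider a self-avoiding path between $H$ and $H'$.
After reversing it if necessary, it has a lift that runs from $\{0\le x_1<L\}$ to $\{x_1\ge\ell\}$, or one that runs from $\{\ell\le x_1<\ell+L\}$ to $\{x_1\ge2\ell\}$.
In the first case, cut the path at the first times when $x_1\ge a_i$.
This shows that $E_{a_0},\dots,E_{a_{k-1}}$ occur disjointly.
The second case is the same after a shift by $\ell$.
The BK inequality now gives
\[
q:=\Prob_{\T',p}(H\conn H')\le2(1-\eps)^k .
\]
Different clusters meeting both $H$ and $H'$ provide disjoint connections.
A second application of the BK inequality therefore yields $X_{\T'}\le q/(1-q)$.

Since $q$ decays exponentially in $m$, we can fix $m=m(d,K,\eps)$ so that $X_{\T'}\le c_1m^{1-d}/2$.
Then \eqref{e:XX} gives $b_r(p)\ge c_1m^{-d}/4$.
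The claim follows from \eqref{e:keycor} and $w_r\ge w_r(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(a) If $\sigma_r(2)>1/2$, then the part $\{r\le x_1<2r\}$ of the cylinder is crossed with probability more than $1/2$, and we are done.
Otherwise $w_r\ge c(d)$ by Proposition \ref{prop:cyl}.
By symmetry, with probability at least $c(d)/d$ some occupied cycle has a winding vector with $u_1\ne0$.
Traversing this cycle repeatedly and lifting it to the cylinder gives a path from $\{x_1<0\}$ to $\{x_1\ge r\}$.
A section of this path crosses $\{0\le x_1<r\}$, and it projects to an occupied crossing of the cut-open torus.

(b) A self-avoiding path in the cylinder from $\{0\le x_1<r\}$ to $\{x_1>Kr\}$ lifts to a path in $\Zd$ from $B_r$ to the complement of $B_{Kr}$.
By Lemma \ref{lem:McD}, condition \eqref{e:H} implies $\sigma_r(K)\le1-\eps$, and Proposition \ref{prop:cyl} applies.

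(c) There is a $\rho\in(0,1]$ such that $\theta_{6n}\ge\rho\,\theta_n$ for all $n$.
The numbers $x_j=V\theta_{6^j}/6^j$ satisfy $x_0=V$, $x_{j+1}\ge\rho x_j/6$ and $x_j\to0$.
The first of them that is at most $\rho/2$ is therefore at least $\rho^2/12$.
For this $j$, inequality \eqref{e:ex2} gives $b_r(p_c)\ge\rho^3/144$.
We conclude by \eqref{e:keycor}.
\end{proof}

\section{The largest cluster and the winding directions}

\begin{proof}[Proof of Theorem \ref{thm3}]
All probabilities are at $p_c$, and we write $b=b_r(p_c)$.
For the upper tail, let $n=\lfloor\omega n_V\rfloor+1$, so that $n\ge n_V+1$.
By the Markov inequality, \eqref{e:dom1} and the definition of $n_V$,
\[
\Prob\big(|\Cmax|>\omega n_V\big)\le\frac{V\theta_n}n\le\frac{V\theta_{n_V+1}}n\le\frac{n_V+1}{\omega n_V}\le\frac2\omega .
\]

For the lower tail we claim that
\begin{equation}\label{e:lower}
\Prob\big(|\Cmax|<n_V/\omega\big)\le\frac{12+8b}\omega .
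\end{equation}
We may assume that $\omega>12+8b$ and $n_V>\omega$, since otherwise the claim is trivial.
Let $n=\lceil n_V/\omega\rceil$.
Then $2\le n\le2n_V/\omega$, and in particular $2n\le n_V$.
Let $Z$ be the number of vertices in clusters of size at least $n$.
By \eqref{e:ex1},
\[
\E[Z]=V\,\Prob\big(|\C(0)|\ge n\big)\ge V\theta_{2n}-2nb\ge n_V-2nb\ge\frac{\omega n}4 .
\]
Let $Y$ be the maximal number of edge-disjoint occupied trees with at least $n$ vertices.
In a spanning tree of a cluster of size at least $n$, split off subtrees by Lemma \ref{lem:tree} with $s=n-1$, until fewer than $s$ edges remain.
If $k\ge1$ subtrees are split off, then the cluster has at most $2sk+s\le3nk$ vertices.
Hence $Z\le3nY$.
With $q=\Prob(|\Cmax|\ge n)$, the BK inequality gives $\Prob(Y\ge k)\le q^k$.
Therefore
\[
\frac{\omega n}4\le\E[Z]\le\frac{3n}{1-q},
\]
that is, $1-q\le12/\omega$.
This proves \eqref{e:lower}.

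By \eqref{e:key}, $14+8b\le414/(1-w_r)^2$, and \eqref{e:cmax} follows.
The lower bound on $n_V$ is immediate from Lemma \ref{lem:tail}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
(a) Signed permutations of the coordinates preserve $\Prob_{\T,p_c}$.
The images of any unit vector $v$ under these maps span $\R^d$.
So there are signed permutations $g_1,\dots,g_d$ and a neighborhood $U$ of $v$ in the unit sphere such that $g_1v_1,\dots,g_dv_d$ is a basis whenever $v_1,\dots,v_d\in U$.
Cover the sphere by $M=M(d)$ such neighborhoods.
For one of them, with probability at least $w_r/M$, some occupied wrapping cycle has $u/|u|\in U$.
The same holds for each $g_iU$.
By the Harris inequality, these $d$ increasing events occur together with probability at least $(w_r/M)^d$.

(b) The lower bound on $w_r$ is Theorem \ref{thm2}(b).
For the upper bound, let $r$ be large and put $s=\lfloor r/(2K+2)\rfloor$.
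The torus is covered by at most $(K+2)^d$ translates of $B_s$.
A wrapping cycle through $x\in B_s$ lifts to a path from $x$ to $x+ru$ with $u\neq0$.
This path leaves $B_{Ks}$, because $r-s>Ks$.
By Lemma \ref{lem:McD} and \eqref{e:H}, each translate is avoided by all occupied wrapping cycles with probability at least $\eps$.
The Harris inequality gives $1-w_r\ge\eps^{(K+2)^d}$.
Tightness of $|\Cmax|/n_V$ now follows from Theorem \ref{thm3}.
\end{proof}

\end{document}
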